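# Semigraphoid inference and Shannon-type inequalities are EXPTIME-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that semigraphoid implication is EXPTIME-complete. The same holds for structural implication, for testing whether a generated semigraphoid is submodular, and for recognising Shannon-type information inequalities. On $n$ variables these problems have time complexity $2^{\Theta(n)}$, unconditionally. The lower bound applies to every sound calculus for conditional independence that contains the semigraphoid rules. We also show that the least multiplier making all structural imsets combinatorial is triply exponential in $n$, and that Markov bases for the elementary imsets have doubly exponential degree.

## 1. Introduction

Hemmecke, Morton, Shiu, Sturmfels and Wienand [1] showed that on five variables a coarsest semigraphoid need not be submodular, and that the semigroup of combinatorial imsets is not normal. These questions came from Studený's programme of mechanising conditional independence inference [2]. Two larger questions lie behind them. Can semigraphoid or structural inference be done efficiently? How badly does normality fail as the number of variables grows? We answer both.

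### 1.1 Definitions

Let $N$ be a set of $n$ elements. Juxtaposition denotes union. A *statement* $A\perp B\mid C$, also written $(A,B|C)$, is a triple of disjoint subsets of $N$. Write $\Sigma\vdash\tau$ if $\tau$ follows from $\Sigma$ and the trivial statements $A\perp\emptyset\mid C$ by symmetry and the rule
$$A\perp BD\mid C\iff A\perp B\mid C\ \text{ and }\ A\perp D\mid BC.\tag{1}$$
The derivable statements form the *semigraphoid generated by* $\Sigma$. A semigraphoid is determined by its elementary statements $(i,j|K)$, which is the description used in [1]. We call these *squares*, and call $ijK$ the *top* of the square.

For a function $f$ from $2^N$ to an abelian group and $\sigma=(A,B|C)$, put
$$u_\sigma=\delta_{ABC}+\delta_C-\delta_{AC}-\delta_{BC}\in\mathbb Z^{2^N},\qquad \Delta f(\sigma)=\langle f,u_\sigma\rangle .$$
Then $\Delta f(A,BD|C)=\Delta f(A,B|C)+\Delta f(A,D|BC)$. We say $f$ is *tight* at $\sigma$ if $\Delta f(\sigma)=0$.

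A real $f$ is *supermodular* if $\Delta f\ge0$ on all squares, and hence on all statements. A *polymatroid* is a nondecreasing $h$ with $h(\emptyset)=0$ and $-h$ supermodular. The *normalisation*
$$\bar f(S)=f(S)-f(\emptyset)-\sum_{i\in S}\bigl(f(i)-f(\emptyset)\bigr)$$
vanishes on sets of size at most one and has $\Delta\bar f=\Delta f$. Normalised supermodular functions are nonnegative and nondecreasing.

A semigraphoid is *submodular* if it is the set of tight statements of a supermodular function. We say $\Sigma$ *structurally implies* $\tau$ if every supermodular function tight on $\Sigma$ is tight at $\tau$. Derivable implications are structural. Structural implications hold for finitely valued random variables, because entropy is a polymatroid.

The vectors $u_\sigma$ for squares $\sigma$ are the *elementary imsets*. An integer vector is *combinatorial* if it is a nonnegative integer combination of them, and *structural* if it is a nonnegative real combination. By duality, $u$ is structural exactly when $\langle f,u\rangle\ge0$ for all supermodular $f$.

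### 1.2 Results

Inputs list the ground set and the statements or subsets involved. Numbers are rationals written in binary.

**Theorem 1.** *The following problems are EXPTIME-complete under polynomial-time many-one reductions.*

- **(a)** *Given $\Sigma$ and $\tau$, does $\Sigma\vdash\tau$?*
- **(b)** *Given $\Sigma$ and $\tau$, does $\Sigma$ structurally imply $\tau$?*
- **(c)** *Is the semigraphoid generated by a given $\Sigma$ submodular?*
- **(d)** *Is an integer vector, given by its nonzero entries, a structural imset? Likewise, is a given linear inequality of Shannon type, that is, valid for all polymatroids?*
- **(e)** *Does a given partial set function extend to a submodular function? Likewise, does it extend to a polymatroid?*
- **(f)** *(Polymatroid bound.) Given constraints $h(T)-h(S)\le b_{S,T}$ with $S\subseteq T$, and a number $b$, does some polymatroid satisfy them and have $h(N)\ge b$?*

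*On inputs of length $\ell$, each can be solved in time $2^{O(n)}\ell^{O(1)}$. There is an $\varepsilon>0$ such that none can be solved deterministically in time $2^{\varepsilon n}\ell^{O(1)}$.*

Parts (a) and (b) follow from a stronger result.

**Theorem 2.** *For every language in EXPTIME there is a polynomial-time map from strings to pairs $(\Sigma,\tau)$ with the following properties. If the string is in the language, then $\Sigma\vdash\tau$. If it is not, then some finitely valued random variables satisfy $\Sigma$ and violate $\tau$.*

So adding sound inference rules, including rules derived from non-Shannon inequalities, can never make the calculus tractable.

For the last theorem, define three constants of an $n$-element ground set.

- $\nu(n)$ is the least positive integer $k$ such that $ku$ is combinatorial for every structural $u$. Question (Q2) of [1] asked whether $\nu(n)=1$.
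- $\lambda(n)$ is the least number such that $\Delta f(\tau)\le\lambda(n)\sum_{\sigma\in\Sigma}\Delta f(\sigma)$ for all supermodular $f$, whenever a set of squares $\Sigma$ structurally implies a square $\tau$.
- $d(n)$ is the least $d$ such that the toric ideal of the elementary imsets, studied in [1, §5], is generated in degrees at most $d$.

**Theorem 3.** *For all large $n$, the three numbers*
$$\log_2\log_2\log_2\nu(n),\qquad \log_2\log_2\lambda(n),\qquad \log_2\log_2 d(n)$$
*lie between $n-6\log_2n$ and $n+1$. Moreover, for every integer $2\le q\le 2^{2^n/n^6}$ there is a structural imset $u$ such that, for positive integers $k$, the imset $ku$ is combinatorial if and only if $q$ divides $k$.*

### 1.3 Previous results

Polynomial algorithms are known for marginal and for saturated statements [3]. Implication for *stable* independence is coNP-complete [4]. Matúš [5] showed that semigraphoid derivations can be exponentially long, but this does not bound other algorithms. Problems (b) and (d) are solved by exponentially large linear programs [6, 7]. Hannula [8] proved that the variant of (d) for *normal* polymatroids is coNP-complete. Problem (e) is studied in [9], and the complexity of (f) is raised in [10].

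Full probabilistic implication is undecidable [11]. That result gives no lower bound for the decidable relaxations considered here. I know of no earlier lower bound beyond NP- or coNP-hardness for any of (a)–(f).

It is known that $\nu(n)=1$ for $n\le4$ and that $\nu(5)>1$ [1]. The Hilbert basis for $n=5$ was computed in [12]. For constants of the type $\lambda(n)$, small cases appear in [2], and Kenig and Suciu [13] proved an upper bound $(2^n)!$. I know of no earlier lower bounds approaching those of Theorem 3. This account of the literature is from memory.

## 2. A game on the cube

A *literal* is a pair $(i,a)\in[m]\times\mathbb F_2$. We identify a word $w\in\mathbb F_2^m$ with its set of literals $\{(i,w_i):i\in[m]\}$. A *subcube* is a product $C=C_1\times\dots\times C_m$ of nonempty subsets of $\mathbb F_2$. A *symmetry* is a permutation of the literals of the form $(i,a)\mapsto(\pi(i),a+t_i)$. It also permutes the words.

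A *game* consists of $m\ge3$, a start word $w^*\neq0$, and a list of *rules* $(C,g,g')$, where $C$ is a subcube and $g,g'$ are symmetries. If $w\in C$, we call $gw$ and $g'w$ *successors* of $w$. We require that there is no infinite chain of successors starting at $w^*$.

The *winning set* $W$ is the smallest set of words that contains $0$ and satisfies, for every rule,
$$w\in C,\quad gw\in W,\quad g'w\in W\quad\Longrightarrow\quad w\in W.\tag{2}$$

**Lemma 4.** *Every language in EXPTIME reduces in polynomial time to the question "$w^*\in W$?", with a number of rules depending only on the language. If the language is decidable in time $2^{O(r)}$ on strings of length $r$, then $m=O(r)$.*

*Proof.* By Chandra, Kozen and Stockmeyer [14], the language is accepted by an alternating Turing machine in polynomial space, or in linear space in the second case. By standard modifications we may assume the following:

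- the machine has one circular tape;
- all its computation paths halt, which is arranged with a counter;
- each nonhalting configuration has two successors, possibly equal;
- it erases the tape before accepting.

Encode a configuration by its state, followed by the tape read from the head position, using fixed-length binary blocks. Encode the accepting state and the blank by zeros.

Fixing a nonhalting state and the scanned symbol defines a subcube $C$. On $C$, each of the two transitions flips prescribed bits and rotates the tape blocks. So the transitions agree on $C$ with symmetries $g,g'$. For a universal state use the rule $(C,g,g')$. For an existential state use $(C,g,g)$ and $(C,g',g')$. Let $w^*$ encode the initial configuration. On reachable configurations, (2) is the definition of acceptance. ∎

All reductions below take polynomial time and use $n=O(m)$ variables when the number of rules is fixed. They therefore prove EXPTIME-hardness; recall that EXPTIME is closed under complement. They also prove the $2^{\varepsilon n}$ lower bound. Indeed, the time hierarchy theorem gives a language decidable in time $2^{O(r)}$ but not $O(2^r)$, and for that language $n=O(r)$.

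The upper bounds are immediate. For (a), compute the closure among the $4^n$ statements. Problems (b), (d), (e) and (f) are linear programs of size $2^{O(n)}\ell^{O(1)}$. For (c), compute the closure and apply the linear programming test of [1].

## 3. Proof of Theorem 2

We encode "$w\in W$" as "the variables belonging to $w$ determine a secret". The countermodel is in the spirit of linear secret sharing. The main point is that a single statement can perform a local rewriting step in exponentially many contexts.

### 3.1 The statements

Fix a game. Superscripts are taken modulo $3$. Introduce variables $\omega$ and $p$. For each $k\in\mathbb Z/3$, introduce variables $s^k$ and $c^k$, and a variable $x^k_l$ for every literal $l$. Put
$$X^k=\{x^k_l: l\text{ a literal}\},\qquad X^k(w)=\{x^k_l:l\in w\}.$$

For each rule $(C,g,g')$ and each $k$ there is a *gadget* with its own variables $d_0,\dots,d_m$. Within this gadget, abbreviate
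$$x_l=x^k_l,\qquad y_l=x^{k+1}_{gl},\qquad z_l=x^{k+2}_{g'l},$$
$$R_i=\{x_{j,b}:j<i,\ b\in\mathbb F_2\}\cup\{y_{j,b},z_{j,b}:j>i,\ b\in\mathbb F_2\}.$$

Let $N$ be the set of all these variables. For each $k$, the list $\Sigma$ contains
$$s^k\perp N\setminus\{s^k,\omega\}\mid\omega,\tag{A1}$$
$$s^k\perp\omega\mid s^{k+1}s^{k+2}p,\tag{A2}$$
$$s^k\perp\omega\mid c^kX^k(0).\tag{A3}$$
For each gadget it contains
$$c^{k+1}c^{k+2}p\ \perp\ s^kX^{k+1}X^{k+2}\mid d_0,\tag{B1}$$
$$d_{i-1}\,y_{i,a}\,z_{i,a}\ \perp\ s^kR_i\mid d_i\,x_{i,a}\qquad(i\in[m],\ a\in C_i),\tag{B2}$$
$$d_m\ \perp\ s^kX^k\mid c^k.\tag{B3}$$
The query $\tau$ is $s^0\perp\omega\mid c^0X^0(w^*)$.

### 3.2 If $w^*\in W$, then $\Sigma\vdash\tau$

Write $K\to v$ for the statement $v\perp\omega\mid K$. Suppose that $v\perp N\setminus\{v,\omega\}\mid\omega$ is available, as it is for $v=s^k$. Then the following rules are derivable. In them, all sets avoid $\omega$, and the left side of an arrow avoids its right side.

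**(R1)** *From $K\to v$ infer $KD\to v$.* We may assume $D\cap K=\emptyset$. The supposed statement gives $v\perp D\mid K\omega$. By (1) we get $v\perp\omega D\mid K$, and then $v\perp\omega\mid KD$.

**(R2)** *From $K\to v$ and $Kv\to v'$ infer $K\to v'$.* By (1), the premises give $\omega\perp vv'\mid K$.

**(R3)** *From $A\perp vR\mid D$ and $KA\to v$, where $K\subseteq R$, infer $KD\to v$.* The first premise gives $v\perp A\mid KD$. By (R1), the second gives $v\perp\omega\mid KDA$. Hence $v\perp A\omega\mid KD$.

We prove by induction on (2) that $c^kX^k(w)\to s^k$ is derivable for all $w\in W$ and all $k$. For $w=0$ this is (A3).

Suppose $w\in C$ and the claim holds for $gw$ and $g'w$. Put
$$K=c^{k+1}c^{k+2}\,p\,X^{k+1}(gw)\,X^{k+2}(g'w).$$
The induction hypothesis, (A2) and (R1) give
$$K\to s^{k+1},\qquad Ks^{k+1}\to s^{k+2},\qquad Ks^{k+1}s^{k+2}\to s^k.$$
By (R2), $K\to s^k$. Applying (R3) to (B1) gives the case $i=0$ of
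$$\{d_i\}\cup\{x_{j,w_j}:j\le i\}\cup\{y_{j,w_j},z_{j,w_j}:j>i\}\ \to\ s^k.$$
Applying (R3) to (B2) with $a=w_i$ passes from $i-1$ to $i$. Finally, applying (R3) to (B3) replaces $d_m$ by $c^k$. This completes the induction.

### 3.3 If $w^*\notin W$, there is a countermodel

Assign to each variable $v$ a subspace $V_v$ of a finite vector space $V$ over $\mathbb F_2$, and put $V_S=\sum_{v\in S}V_v$. Restrict a uniformly random linear functional on $V$ to each $V_v$. The resulting random variables have joint entropies $\dim V_S$. Thus $A\perp B\mid C$ holds exactly when $V_{AC}\cap V_{BC}=V_C$. By the modular law, this is equivalent to
$$V_A\cap V_{BC}\subseteq V_C.\tag{3}$$

Let $V$ have a basis consisting of vectors $\mathbf s^k$ and $\mathbf e^k(l,w)$, where $k\in\mathbb Z/3$, $w$ is any word, and $l\in w$. Define
$$V_\omega=V,\qquad V_{s^k}=\langle\mathbf s^k\rangle,\qquad V_p=\langle\mathbf s^0+\mathbf s^1+\mathbf s^2\rangle,$$
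$$V_{x^k_l}=\langle\mathbf e^k(l,w):w\ni l\rangle,\qquad V_{c^k}=\Bigl\langle\mathbf s^k+\sum_{l\in w}\mathbf e^k(l,w):w\in W\Bigr\rangle.$$

We have
$$\mathbf s^k\in V_{c^kX^k(w)}\iff w\in W.$$
Indeed, a representation of $\mathbf s^k$ must use some generator of $V_{c^k}$. It cannot use the generator of a word $w'\ne w$, because for $l\in w'\setminus w$ the coordinate $\mathbf e^k(l,w')$ could not be cancelled. The converse is clear.

Consequently (A3) holds and $\tau$ fails, with conditional mutual information exactly $1$. Statements (A1) and (A2) hold because the conditioning space contains $\mathbf s^k$.

Now fix a gadget. For $\alpha:\mathbb F_2^m\to\mathbb F_2$ put $|\alpha|=\sum_w\alpha(w)\in\mathbb F_2$, and define
$$\begin{aligned}
\xi_i(\alpha)&=\sum_w\alpha(w)\,\mathbf e^k((i,w_i),w),\\
\eta_i(\alpha)&=\sum_w\alpha(w)\,\mathbf e^{k+1}(g(i,w_i),gw),\\
\zeta_i(\alpha)&=\sum_w\alpha(w)\,\mathbf e^{k+2}(g'(i,w_i),g'w).
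\end{aligned}$$
These $3m$ linear maps are injective and use disjoint sets of basis vectors. Moreover, $\xi_i(\alpha)\in V_{x_{i,a}}$ exactly when $\alpha$ is supported on $\{w:w_i=a\}$. The same holds for $\eta_i$ with $y_{i,a}$, and for $\zeta_i$ with $z_{i,a}$.

For $0\le i\le m$, let $P_i$ be the vector space of pairs $(\alpha,\beta)$ such that:

1. $\alpha$ is supported on $g^{-1}W$, and $\beta$ is supported on $g'^{-1}W$;
2. every word $w$ in either support has $w_j\in C_j$ for all $j\le i$;
3. for each prefix of length $i$, the functions $\alpha$ and $\beta$ have the same sum over the words with that prefix.

Define $V_{d_i}=\Phi_i(P_i)$, where
$$\Phi_i(\alpha,\beta)=|\alpha|\,\mathbf s^k+\sum_{j\le i}\xi_j(\alpha)+\sum_{j>i}\bigl(\eta_j(\alpha)+\zeta_j(\beta)\bigr).$$
We check (3) for each gadget statement. In each case, let $\mathbf v$ lie in the intersection on the left of (3).

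**(B1).** We can write
$$\mathbf v=|\alpha|\mathbf s^{k+1}+\sum_j\eta_j(\alpha)+|\beta|\mathbf s^{k+2}+\sum_j\zeta_j(\beta)+\epsilon(\mathbf s^0+\mathbf s^1+\mathbf s^2),$$
with $\alpha,\beta$ satisfying condition 1. The spaces of $s^k$, $X^{k+1}$, $X^{k+2}$ and $d_0$ do not involve $\mathbf s^{k+1}$ or $\mathbf s^{k+2}$. Hence $|\alpha|=|\beta|=\epsilon$. So $(\alpha,\beta)\in P_0$ and $\mathbf v=\Phi_0(\alpha,\beta)\in V_{d_0}$.

**(B2).** Write $\mathbf v=\Phi_{i-1}(\alpha,\beta)+\mathbf y+\mathbf z$, with $(\alpha,\beta)\in P_{i-1}$, $\mathbf y\in V_{y_{i,a}}$ and $\mathbf z\in V_{z_{i,a}}$. The spaces of $s^k$, $R_i$, $d_i$ and $x_{i,a}$ involve none of the basis vectors used by $\eta_i$ or $\zeta_i$. Hence $\eta_i(\alpha)=\mathbf y$ and $\zeta_i(\beta)=\mathbf z$.

So $\alpha$ and $\beta$ are supported on $\{w:w_i=a\}$. Since $a\in C_i$, conditions 2 and 3 for $i-1$ now imply conditions 2 and 3 for $i$. Thus $(\alpha,\beta)\in P_i$, and
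$$\mathbf v=\Phi_i(\alpha,\beta)+\xi_i(\alpha)\in V_{d_i}+V_{x_{i,a}}.$$

**(B3).** If $(\alpha,\beta)\in P_m$, then $\alpha=\beta$, and its support lies in $C\cap g^{-1}W\cap g'^{-1}W$. By (2), this set is contained in $W$. Hence $V_{d_m}\subseteq V_{c^k}$.

This proves Theorem 2, and with it Theorem 1(a) and (b). ∎

## 4. Submodularity, extension and the polymatroid bound

### 4.1 Proof of Theorem 1(c)

Add variables $v,a,b,b'$ to $N$, obtaining $N^+$. Let $\Sigma^+$ consist of $\Sigma$ together with:

- $y\perp N^+\setminus\{y,\omega\}\mid\omega$, for every $y\in N^+\setminus\{\omega\}$;
- the unconditional statements $s^0\perp c^0X^0(w^*)$, $\ s^0\perp s^1$, $\ a\perp b$ and $v\perp b'$;
- $s^0b\to a$, $\ ab'\to v$, $\ va\to b$, $\ va\to b'$, and $v\to y$ for every $y\in N\setminus\{\omega\}$.

Rules (R1)–(R3) now apply to every variable other than $\omega$.

*Suppose $w^*\in W$.* From $\tau$ and $s^0\perp c^0X^0(w^*)$, rule (R3) gives $\emptyset\to s^0$. Then $b\to a$ follows, and $a\perp b$ gives $\emptyset\to a$. In the same way $\emptyset\to v$. Hence $\emptyset\to y$ for all $y\ne\omega$.

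With the first group of statements, this gives $y\perp N^+\setminus\{y\}$ for all $y\neq\omega$. So every square, and hence every statement, is derivable. This semigraphoid is submodular, as witnessed by $f=0$.

*Suppose $w^*\notin W$.* We show that $s^1\perp\omega$ is structurally implied by $\Sigma^+$ but not derivable. The generated semigraphoid is then not submodular.

Condition (3) defines a semigraphoid even in infinite dimension. It is symmetric by the modular law. It satisfies (1) because it says that the monotone map $S\mapsto V_A\cap V_S$ takes equal values at $C$ and $BC$.

Tensor the model of §3.3 with a space of countably infinite dimension, and let $V_v$ be the resulting total space. Let $V_a$ be a new direct summand of countably infinite dimension. Let $V_b$ and $V_{b'}$ be the graphs of isomorphisms $V_{s^0}\to V_a$ and $V_a\to V_v$. Enlarge $V_\omega$ to $V_v\oplus V_a$. This model satisfies $\Sigma^+$ and violates $s^1\perp\omega$, so that statement is not derivable.

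Now let $f$ be supermodular and tight on $\Sigma^+$. For $S\not\ni\omega$, put $h(S)=\Delta f(S,\omega|\emptyset)$. The first group of statements makes $S\mapsto f(S\omega)$ modular. So $h$ is a polymatroid, and $\Delta h=-\Delta f$ on statements avoiding $\omega$. Tightness at $K\to y$ means $h(Ky)=h(K)$. Therefore
$$h(a)+h(b)=h(ab)\le h(s^0ab)=h(s^0b)\le h(s^0)+h(b).$$
This gives $h(a)\le h(s^0)$, and similarly $h(v)\le h(a)$. On the other hand,
$$h(s^0)+h(s^1)=h(s^0s^1)\le h(vs^0s^1)=h(v).$$
Hence $h(s^1)=0$, as required. ∎

### 4.2 Proof of Theorem 1(e) and (f)

Return to $N,\Sigma,\tau$ of §3. The ranks in the countermodel are hard to compute, so we pad them to known values. Put $H=\dim V=3+3m2^m$ and $N_0=N$. For $j=1,2,3$, let $N_j$ consist of a new element $*_j$ and a new element $\sigma_j$ for each $\sigma\in\Sigma\cup\{\tau\}$. Put $N'=N_0N_1N_2N_3$. Prescribe
$$h(\emptyset)=0,\qquad h(N_j)=H\quad(0\le j\le3),\qquad h(N')=4H.$$
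For each $\sigma=(A,B|C)$ in $\Sigma\cup\{\tau\}$, put $A'=A\sigma_1$, $B'=B\sigma_2$ and $C'=C\sigma_3$. Prescribe
$$h(C')=H,\qquad h(A'C')=h(B'C')=2H,\qquad h(A'B'C')=\begin{cases}3H&\sigma\in\Sigma,\\3H-1&\sigma=\tau.\end{cases}$$

Suppose a submodular extension exists. The equation $h(N')=\sum_jh(N_j)$ makes $h$ tight at each statement $N_j\perp N_0\cdots N_{j-1}$, and hence at the corresponding statements for subsets. So $h(S)=\sum_jh(S\cap N_j)$ for all $S$. It follows that $\Delta h(A',B'|C')=\Delta h(A,B|C)$. Thus $h$ is tight on $\Sigma$ but not at $\tau$, and $w^*\notin W$.

Conversely, suppose $w^*\notin W$, and let $h$ be the rank function of §3.3. Give each $*_j$ a new direct summand of dimension $H$. Give $\sigma_1,\sigma_2,\sigma_3$ subspaces of the respective summands, of dimensions
$$H-h(AC)+h(C),\qquad H-h(BC)+h(C),\qquad H-h(C).$$
The resulting polymatroid has all the prescribed values. This proves (e).

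For (f), replace each prescription $h(S)=b$ by the constraints $h(S)-h(\emptyset)\le b$ and $h(N')-h(S)\le4H-b$. A polymatroid satisfies all these constraints and has $h(N')\ge4H$ exactly when it has the prescribed values. ∎

## 5. Unconditional inequalities

Part (d) needs a different construction. Turning the derivation of §3.2 into one inequality can produce a multiplier with exponentially many digits. We instead simulate a discounted version of the game, as in the linear programs for Markov decision processes. Errors then contract.

### 5.1 Two tools

For sets $P_1,\dots,P_k$, define
$$\mu[P_1,\dots,P_k](S)=\max\bigl(0,\ \#\{j:P_j\subseteq S\}-1\bigr).$$
This function is supermodular. Indeed, $J\mapsto\max(0,|J|-1)$ is nondecreasing and supermodular, while $J(S)=\{j:P_j\subseteq S\}$ satisfies $J(S\cap T)=J(S)\cap J(T)$ and $J(S\cup T)\supseteq J(S)\cup J(T)$.

**Lemma 5.** *Let $\mathcal D\subseteq2^N$ be closed under taking subsets. Suppose $f:\mathcal D\to\mathbb R$ has $\Delta f\ge0$ on all squares with top in $\mathcal D$. Then $f$ has a supermodular extension with $\Delta f>0$ on all other squares.*

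*Proof.* Treat the sets $S\notin\mathcal D$ in order of increasing size. Choose $f(S)$ so large that $\Delta f>0$ on every square with top $S$. ∎

### 5.2 Primitive constraints

The ground set now consists of the set $X$ of literals and a set of *names*. Each name $q$ carries an array $y_q:\mathbb F_2^m\to\mathbb R_{\ge0}$. We use three kinds of constraint. Each has an *error*, which is a linear form in a set function $f$. Two kinds also have a *side condition*.

**(Z)** The constraint is $y_o\le0$. Its error is $f(Xo)$.

**(T)** The constraint is $y_p(w)\le y_q(w+t)$ for all $w\in C$. Here $p\ne q$, $t\ne(1,\dots,1)$, and $|C_i|=1$ whenever $t_i=1$. Define the disjoint sets
$$\begin{aligned}
V&=\{p\}\cup\{(i,a):t_i=1,\ a\in C_i\},\\
U&=\{q\}\cup\{(i,a+1):t_i=1,\ a\in C_i\},\\
Y&=\{(i,a):t_i=0,\ a\in C_i\}.
\end{aligned}$$
The error is $f(V)+\Delta f(V,Y|U)$. The side condition is that either $t=0$, or $y_p$ vanishes off $C$ and $y_q$ vanishes off $C+t$.

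**(S)** The constraint is $y_a+y_b\le y_l+y_h$, for four distinct names. The error is $\Delta f(a,b|l)+\Delta f(abl,X|h)$. The side condition is that equality holds and that $y_l\le\min(y_a,y_b)$.

**Lemma 6.**

1. *Let $f$ be normalised and supermodular. Then all errors are nonnegative, and the arrays $y_q(w)=f(q\cup w)$ satisfy each constraint after its error is added to the right side.*
2. *Consider a list of constraints, any two of which share at most one name. Suppose nonnegative arrays satisfy these constraints and their side conditions. Then some normalised supermodular $f$ has $f(q\cup w)=y_q(w)$ for all $q,w$, and has all errors zero.*

*Proof.* (1) Nonnegativity is clear, and (Z) follows from monotonicity. For any disjoint $U,V,Y$ and any $K\subseteq Y$,
$$\begin{aligned}
f(VK)-f(V)&\le f(UVK)-f(UV)\\
&=f(UK)-f(U)+\Delta f(V,K|U)\\
&\le f(UK)+\Delta f(V,Y|U).
\end{aligned}\tag{4}$$
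For (T), take $K=w\cap Y$. Then $VK=p\cup w$ and $UK=q\cup(w+t)$.

For (S), let $K=w$. Supermodularity gives
$$f(aK)\le f(alK)-f(al),\qquad f(bK)\le f(blK)-f(bl),$$
$$f(alK)+f(blK)\le f(ablK)+f(lK).$$
By (4), we also have $f(ablK)\le f(abl)+f(hK)+\Delta f(abl,X|h)$. Adding these four inequalities proves the claim.

(2) Put $F=\sum_{q,w}y_q(w)\,\mu[q,w]$. For each name $q$, use $F$ on the subsets of $Xq$. This gives the required values, vanishes on sets of size at most one, and makes the errors of type (Z) zero.

For a constraint (T), use on the subsets of $UVY$ the function
$$\sum_{w\in C}\Bigl(y_p(w)\,\mu[U,V,w\cap Y]+\bigl(y_q(w+t)-y_p(w)\bigr)\,\mu[U,w\cap Y]\Bigr).$$
For a constraint (S), use on the subsets of $X\cup\{l,a,b,h\}$ the function
$$\sum_w\Bigl(y_l(w)\,\mu[l,a,b,h,w]+(y_a-y_l)(w)\,\mu[a,h,w]+(y_b-y_l)(w)\,\mu[b,h,w]\Bigr).$$
All coefficients are nonnegative, so both functions are supermodular. Substitution shows that each individual $\mu$ has zero error. For (T), this uses $w\cap Y\ne\emptyset$.

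Both functions agree with $F$ on sets containing at most one name. For (S), this follows from $y_h=y_a+y_b-y_l$. For (T), the formula gives exactly the terms of $F$ indexed by $(p,w)$ and $(q,w+t)$ with $w\in C$. If $t=0$, no other word is contained in $UVY$. If $t\ne0$, the other terms vanish by the side condition.

Any two of the domains used share at most one name. So the functions agree on overlaps, and Lemma 5 extends them to a supermodular $f$. ∎

### 5.3 Proof of Theorem 1(d)

We build two compound constraints. Each use of either one has its own fresh names.

**Mean: $y_p\le\frac12(y_l+y_h)$.** Use (S) with fresh names $a,b$, together with the constraints $y_p\le y_a$ and $y_p\le y_b$ of type (T). If $y_l\le y_h$ and $y_p=\frac12(y_l+y_h)$, then $y_a=y_b=y_p$ satisfies these constraints and their side conditions.

**Move: $y_p\le y_q\circ g$, for a symmetry $g$.** First suppose $g$ flips one coordinate or transposes two. Fixing those coordinates partitions the cube into at most four subcubes $D$. On each, $g$ is a translation by some $t$ supported on the fixed coordinates. For each $D$, take fresh names $p',q'$ and three constraints of type (T):
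$$y_p\le y_{p'}\text{ on }D,\qquad y_{p'}(w)\le y_{q'}(w+t)\text{ for }w\in D,\qquad y_{q'}\le y_q\text{ on }D+t.$$
If $y_p=y_q\circ g$, then $y_{p'}=y_p\mathbf 1_D$ and $y_{q'}=y_q\mathbf 1_{D+t}$ satisfy these constraints and their side conditions. A general symmetry is a nonempty product of $O(m)$ flips and transpositions. We chain the corresponding moves through fresh names.

Given a game, take names $o,e,c,z$ and impose
$$y_o\le0,\qquad y_e\le y_e\circ\mathrm{flip}_i\ \ (i\in[m]),\qquad y_c\le\tfrac12(y_o+y_e),\qquad y_z(0)\le y_c(0).$$
For each rule $(C,g,g')$, take five fresh names, written $1,\dots,5$, and impose
$$y_1\le y_z\circ g,\qquad y_2\le y_z\circ g',\qquad y_3\le\tfrac12(y_o+y_1),\qquad y_4\le\tfrac12(y_2+y_e),$$
$$y_5\le\tfrac12(y_3+y_4),\qquad y_z\le y_5\text{ on }C.$$
This uses $O(m)$ names and primitive constraints. No two primitive constraints share two names. Let $E(f)$ be the sum of all their errors.

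**Claim.** *The inequality*
$$2f(z\cup w^*)\le f(e\cup 0)+4E(f)\tag{5}$$
*holds for all normalised supermodular $f$ if and only if $w^*\in W$.* Here $0$ is the all-zero word.

Suppose $w^*\in W$. Put $y_q(w)=f(q\cup w)$ and $\theta=y_e(0)$. The flip constraints bound $y_e(w)$ by $\theta$ plus their errors, using each flip at most once. Chaining the constraints by Lemma 6(1) gives
$$y_z(0)\le\tfrac12\theta+E,\qquad y_z(w)\le\tfrac14\bigl(\theta+y_z(gw)+y_z(g'w)\bigr)+E\quad(w\in C).$$
In each chain, every primitive error occurs with weight at most one. Induction on (2) now gives $y_z(w)\le\frac12\theta+2E$ for all $w\in W$. This proves (5).

Suppose $w^*\notin W$. For $w$ reachable from $w^*$, let $\rho(w)$ be the length of the longest chain of successors starting at $w$. Put $y_o=0$, $y_e=1$, $y_c=\frac12$, and
$$y_z(w)=\begin{cases}\frac12+\frac12\,4^{-\rho(w)}&\text{if $w$ is reachable and }w\notin W,\\[2pt] \frac12&\text{otherwise.}\end{cases}$$
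For each rule, define $y_1,\dots,y_5$ by equality in their constraints. The inputs of every mean are correctly ordered, since $0\le y_z\le1$ and $y_3\le\frac12\le y_4$.

It remains to check that, for $w\in C$,
$$y_z(w)\le y_5(w)=\tfrac14\bigl(1+y_z(gw)+y_z(g'w)\bigr).$$
This is clear if $y_z(w)=\frac12$. Otherwise, by (2), one of $gw,g'w$ lies outside $W$. That word is reachable and has smaller $\rho$, which gives the inequality.

Lemma 6(2) therefore yields $f$ with $E(f)=0$, $f(e\cup0)=1$ and $f(z\cup w^*)>\frac12$. This violates (5) and proves the claim.

Substituting $\bar f$ in (5) gives an inequality $\langle f,u\rangle\ge0$, where $u$ has polynomially many nonzero entries, all polynomially bounded integers. By the claim, $u$ is structural exactly when $w^*\in W$.

Finally, $u$ is orthogonal to modular functions, and every supermodular function is a modular function minus a polymatroid. So $u$ is structural exactly when $\langle h,u\rangle\le0$ is of Shannon type. This completes the proof of Theorem 1. ∎

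## 6. Proof of Theorem 3

### 6.1 Upper bounds

Elementary imsets have Euclidean norm $2$. By Hadamard's inequality, every minor of their matrix has absolute value at most $D=2^{2^n}$.

By Carathéodory's theorem and Cramer's rule, every structural imset becomes combinatorial after multiplication by some positive integer at most $D$. Hence $\nu(n)\le D!$.

The cone of normalised supermodular functions is pointed. By Cramer's rule, each extreme ray has a generator $f$ whose values $\Delta f$ on squares are minors up to sign, and so are integers in $[0,D]$. For such $f$, the sum $\sum_{\sigma\in\Sigma}\Delta f(\sigma)$ is either at least $1$ or zero. If it is zero and $\Sigma$ structurally implies $\tau$, then $\Delta f(\tau)=0$. Hence $\lambda(n)\le D$.

The toric ideal of an integer matrix with rank $r$, with $s$ columns and with minors bounded by $D$ is generated in degrees at most $(r+1)(s-r)D$ [15, Theorem 4.7]. Hence $d(n)\le2^{O(n)}D$. These three bounds give the upper estimates in Theorem 3.

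For the lower bounds, we build the equation $qx=qy$ into a face of the imset cone. Encoding arithmetic by small configurations goes back to von Staudt. Here we must fit almost $2^n$ of them into $n$ variables.

### 6.2 Addresses

Put $L=\lceil2^n/n^6\rceil$.

**Lemma 7.** *For large $n$, a set of size $n-36$ has distinct subsets $B_1,\dots,B_L$ of equal size with the following properties: $|B_t\triangle B_{t+1}|=2$, and $B_t\cup B_{t+1}$ contains no other $B_s$.*

*Proof.* List all $r$-subsets $A_1,A_2,\dots$ of $\mathbb Z/2r$ so that consecutive ones differ by one exchange. This is the revolving-door order [16]. Following Graham and Sloane [17], colour each subset by the sum $\chi(A)$ of its elements. Sets differing by one exchange have different colours.

Add two registers of $\lceil\log_2 2r\rceil$ bits each. Represent each bit by the choice of one element from its own pair. We walk through the list $A_1,A_2,\dots$. While at $A_s$, register $s\bmod2$ holds $\chi(A_s)$. Change the other register to $\chi(A_{s+1})$, flipping each incorrect bit once, and then move to $A_{s+1}$.

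The sets visited are distinct and have equal size. Consecutive ones differ by one exchange. The union across a bit flip contains no third visited set.

Suppose the union across a move from $A_s$ to $A_{s+1}$ contained a third visited set. That set would have the same register contents, and its first part would be some $A_{s'}\subset A_s\cup A_{s+1}$ with $s'\ne s,s+1$. Then $\chi(A_{s'})$ differs from both $\chi(A_s)$ and $\chi(A_{s+1})$. So it is in neither register, a contradiction.

Choose $r$ maximal with $2r+4\lceil\log_2n\rceil\le n-36$. The walk visits at least $\binom{2r}{r}=\Omega(2^n/n^5)$ sets. ∎

### 6.3 A layered system of equations

Fix $2\le q\le2^L$. We compute $qx$ from $x$ by doubling and adding, in $\lfloor\log_2q\rfloor\le L$ layers. Each layer has five unknowns: a copy of $x$, an input $a$, and
$$a'=a,\qquad a''=a+a',\qquad a'''=a''\ \text{ or }\ a'''=a''+x.$$
The last choice follows the next binary digit of $q$. In the first layer we impose $a=x$. Equations between consecutive layers copy $x$, and copy the output $a'''$ to the next input.

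Run a second such chain for $y$. Equate the two outputs in the last layer. Finally, add the *special equation* $x=y$ in the first layer.

Arrange the unknowns in ten columns. Let the input and output columns swap roles in successive layers, so that every equation between layers stays within one column.

Without the special equation, the solutions in an abelian group correspond to the pairs $(x,y)$ with $qx=qy$. The full system has a positive real solution with $x=y=1$.

### 6.4 Realising the system

We use two kinds of *cell*. In each, $B$ is a set and $1,2,3,4$ denote distinct elements outside $B$.

- A **wire** $(B;1,2,3)$ has support $B123$ and carries a function $a\,\mu[B1,B2,B3]$. Its *ports* are $B12,B13,B23$, with values $a,a,a$.
- An **adder** $(B;1,2,3,4)$ has support $B1234$ and carries a function $a\,\mu[B1,B2,B3]+b\,\mu[B1,B2,B4]$. Its ports are $B13,B23,B14,B24,B12$, with values $a,a,b,b,a+b$.

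A cell's function is defined on the subsets of its support. It vanishes on those that contain none of the cell's ports.

Divide the 36 remaining elements into *blocks*: a pair $\{j',j''\}$ for each column $j$, and four quadruples. The unknown in layer $t$ and column $j$ is represented by the port $B_tj'j''$. To *link* disjoint pairs $\{\alpha,\beta\}$ and $\{\gamma,\delta\}$ in layer $t$, use the wires $(B_t;\alpha,\beta,\gamma)$ and $(B_t;\beta,\gamma,\delta)$. Realise the equations as follows.

- For an equality within a layer, link the two column pairs.
- Each layer has at most four sum equations. Give each an adder with base $B_t$ on its own quadruple. Link its pairs $13$, $14$ and $12$ to the columns of the two summands and the sum.
- For an equality in column $j$ between layers $t$ and $t+1$, use the wire with base $(B_t\cap B_{t+1})\cup\{j'\}$ on the triple $(B_t\triangle B_{t+1})\cup\{j''\}$. Its ports are $B_tj'j''$, $B_{t+1}j'j''$ and $B_tB_{t+1}j'$.

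All ports have the same size. The layout has the following property.

> $(*)$ If the intersection of the supports of two cells contains a port of either cell, then it equals that port, and it is a port of both.

Within one layer, each link joins two different blocks, and no two links join the same two blocks. So two supports share at most two elements outside $B_t$. The only pair in a cell that does not give a port is the pair $34$ of an adder, and it lies in no other cell of that layer.

Every port contains some $B_s$. So cells inside different layers do not contain each other's ports. By Lemma 7, if the intersection of the wire between layers $t,t+1$ in column $j$ with another support contains a port, then that intersection is $B_tj'j''$ or $B_{t+1}j'j''$, and it is a port of both cells. This proves $(*)$, and shows that ports are shared only as the equations prescribe.

By $(*)$, the positive solution defines a single function on the family $\mathcal D$ of all subsets of supports. Lemma 5 extends it to a supermodular $f^+$. The set $\mathcal M^+$ of tight squares of $f^+$ consists exactly of the tight squares of the cell functions.

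Let $\kappa=(B_1;\alpha,\beta,\gamma)$ be the first wire in the link for the special equation. Its ports are:

- $P_1=B_1\alpha\beta$, which represents $x$;
- $P_2=B_1\beta\gamma$, which the second wire ties to $y$;
- $P_3=B_1\alpha\gamma$, which lies in no other cell.

By $(*)$, the support $U$ of $\kappa$ is maximal in $\mathcal D$. Applying Lemma 5 to $\mathcal D\setminus\{U\}$ gives a supermodular $f$ whose set of tight squares is
$$\mathcal M=\mathcal M^+\setminus\{\text{squares with top }U\}.$$
The squares removed are $e=(\alpha,\beta|B_1\gamma)$, $\ e'=(\beta,\gamma|B_1\alpha)$ and $(\alpha,\gamma|B_1\beta)$. Let $P$ be the port of the final output of the chain for $x$.

**Lemma 8.**

1. *If $g$ takes values in any abelian group and is tight on $\mathcal M$, then*
$$\bar g(P)=q\,\bar g(P_1)=q\,\bar g(P_2),\qquad \Delta g(e)-\Delta g(e')=\bar g(P_1)-\bar g(P_2).$$
2. *Some $g_q:2^N\to\mathbb Z/q$ is tight on $\mathcal M^+\setminus\{e\}$ and has $\Delta g_q(e)=1$.*

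*Proof.* (1) Assume $g=\bar g$. If a subset of a support contains no port, then all squares below it belong to $\mathcal M$. By induction on size, $g$ vanishes on such subsets. This gives the formula for $\Delta g(e)-\Delta g(e')$.

Consider a cell other than $\kappa$, and omit its base $B$ from the notation. In a wire, tightness gives
$$g(123)=g(12)+g(13)=g(12)+g(23)=g(13)+g(23).$$
So the three port values are equal.

In an adder, the following squares are tight:

- $(2,3|1)$, $(1,3|2)$, $(2,4|1)$ and $(1,4|2)$. They give $g(13)=g(23)=:a$ and $g(14)=g(24)=:b$.
- $(3,4|1)$ and $(3,4|2)$. They give $g(134)=g(234)=a+b$.
- $(1,2|34)$. It gives $g(1234)=2a+2b$.
- $(2,4|13)$. It gives $g(123)=2a+b$, and hence $g(12)=a+b$.

So the port values solve the system without its special equation. This proves (1).

(2) Take the solution $x=1$, $y=0$ in $\mathbb Z/q$ of the system without the special equation. On each cell other than $\kappa$, use the cell function with the resulting coefficients. On $\kappa$, use the indicator of the condition $P_1\subseteq S$. These functions agree on overlaps by $(*)$. Extend by zero outside $\mathcal D$.

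A square that is tight for a positive combination of supermodular functions is tight for each of them. So $g_q$ is tight on the squares of $\mathcal M^+$ in every cell other than $\kappa$. In $\kappa$, the indicator has nonzero $\Delta$ only on squares $(i,j|K)$ with $i,j\in P_1\subseteq ijK$. The only such square in $\mathcal M^+$ is $e$, where the value is $1$. ∎

### 6.5 The lower bounds

**The multiplier $\nu(n)$.** Let $\Lambda$ be the lattice generated by the $u_\sigma$ with $\sigma\in\mathcal M$, and put $u_0=u_e-u_{e'}$. The function $S\mapsto\delta_S+\Lambda$, with values in $\mathbb Z^{2^N}/\Lambda$, is tight on $\mathcal M$. By Lemma 8(1), $qu_0\in\Lambda$. For a large integer $R$, put
$$u=u_0+R\sum_{\sigma\in\mathcal M}u_\sigma.$$
Then $qu$ is a nonnegative integer combination of the $u_\sigma$ with $\sigma\in\mathcal M$. So $u$ is structural, $\langle f,u\rangle=0$, and $ku$ is combinatorial whenever $q$ divides $k$.

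Conversely, suppose $ku$ is combinatorial. Pairing with $f$ shows that its representation uses only squares in $\mathcal M$. Pairing with $g_q$ then gives $k=0$ in $\mathbb Z/q$. This proves the last assertion of Theorem 3.

It follows that $\nu(n)$ is divisible by every $q\le2^L$. Since $\operatorname{lcm}(1,\dots,Q)\ge2^Q$ for $Q\ge7$ [18], we obtain $\nu(n)\ge2^{2^L}$.

**The constant $\lambda(n)$.** Choose squares $\sigma_1$ and $\tau$ with tops $P_1$ and $P$. If $g$ is tight on $\mathcal M$, then $\bar g$ vanishes on proper subsets of ports. Hence
$$\Delta g(\tau)=\bar g(P)=q\,\bar g(P_1)=q\,\Delta g(\sigma_1).$$
So $\mathcal M\cup\{\sigma_1\}$ structurally implies $\tau$. For our function $f$, the values of $\Delta f$ on these premises sum to $1$, while $\Delta f(\tau)=q$. Taking $q=2^L$ gives $\lambda(n)\ge2^L$.

**The degree $d(n)$.** The relation $qu_e-qu_{e'}\in\Lambda$ gives two nonnegative integer representations of one imset. Both are supported on $\mathcal M^+$, and their coefficients at $e$ differ.

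Pairing with $f^+$ shows that every nonnegative representation of this imset is supported on $\mathcal M^+$. Pairing with $g_q$ shows that, in the integer ones, the coefficients at $e$ are all congruent modulo $q$.

The moves given by any binomial generating set of the toric ideal connect all nonnegative integer representations [15, Theorem 5.3]. Some move must therefore change the coefficient at $e$ by at least $q$. Hence $d(n)\ge2^L$.

Since $\log_2L\ge n-6\log_2n$, Theorem 3 follows. ∎

## 7. What is not covered

The countermodels in Theorem 2 are not strictly positive distributions. So the theorem does not apply to calculi that include the intersection axiom, such as graphoids. I also have not determined the complexity of recognising combinatorial imsets.
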